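\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Kdo}{\mathcal K^d_o}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A finite form of Mahler's inequality]{Macbeath's problem for Holmes-Thompson volume and a finite form of Mahler's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Macbeath, no convex body is approximated worse in volume by inscribed polytopes than a Euclidean ball. We show that for an origin-symmetric convex body $B$ in $\R^d$ the error is controlled by the volume product. For every $n\geq 2^d$, the best inscribed polytope with at most $n$ vertices misses at most a $Cd^{13}n^{-2/(d-1)}\delta$ fraction of $B$, where $\delta$ is the relative deficit of $B$ in Mahler's inequality. Consequently, Mahler's bound $4^d/d!$ remains valid if $B$ and its polar are replaced by suitable inscribed polytopes with $d^{O(d)}$ vertices. This solves the minimum problem of L\'angi and Wang for Holmes-Thompson volume in every dimension, for all $n\geq (Cd)^{7d}$. The argument contains a short proof of the symmetric Mahler inequality by heat flow.
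\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

What proportion of the volume of a convex body can be captured by the convex hull of $n$ of its points? Sas \cite{Sas} in the plane, and Macbeath \cite{Macbeath} in every dimension, showed that this proportion is smallest for ellipsoids. L\'angi and Wang \cite{LW} raised the same question for the unit ball of a normed space, with volume measured intrinsically. For Busemann volume the minimum is given by Macbeath's theorem. For Holmes-Thompson volume the problem is of a different nature, since in the limit $n\to\infty$ it becomes Mahler's problem on the minimal volume product. L\'angi and Wang solved it for quadrilaterals in the plane, and conjectured that in the plane hexagons already reach Mahler's bound.

Mahler \cite{Mahler} conjectured that the volume product of an origin-symmetric convex body in $\R^d$ is at least $4^d/d!$, and proved this for $d=2$. Bourgain and Milman \cite{BM} obtained the bound up to an exponential factor, and Iriyeh and Shibata \cite{IS} settled the case $d=3$. A recent manuscript of OpenAI \cite{OAI} proves it in all dimensions, with equality exactly for linear images of Hanner polytopes. Stability estimates are known in dimensions two and three \cite{BMMR,FHMRZ}, for unconditional bodies \cite{KZ}, and near Hanner polytopes \cite{NPRZ,Kim}.

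Our goal is to show that in every dimension Mahler's bound is already reached by an inscribed polytope whose number of vertices depends only on the dimension. General approximation theorems do not give this, since for a body of nearly minimal volume product there is almost no volume to spare. We need the error of approximation to vanish linearly with the deficit in Mahler's inequality, and we prove this with a constant polynomial in the dimension.

Throughout, $d\geq2$, and $\Kdo$ is the family of convex bodies in $\R^d$ symmetric about the origin $o$. For $B\in\Kdo$ we write $B^\circ$ for its polar, $h_B$ for its support function, and $\|\cdot\|_B$ for the norm with unit ball $B$. Lebesgue measure is $\lambda_d$, the Euclidean norm is $|\cdot|$, and $\kappa_d$ is the volume of the Euclidean unit ball. The cofactor matrix of a matrix $A$ is $\Cof A$. The letter $C$ stands for positive absolute constants, which may change from line to line.

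\begin{definition}
For $B\in\Kdo$, let $Q_n(B)$ be a polytope of largest volume in $B$ with at most $n$ vertices. Its \emph{Holmes-Thompson volume} and the \emph{Mahler deficit} of $B$ are
\[
\mu_n^{HT}(B)=\frac{\lambda_d(Q_n(B))\lambda_d(B^\circ)}{\kappa_d}
\quad\hbox{and}\quad
\delta(B)=1-\frac{4^d}{d!\,\lambda_d(B)\lambda_d(B^\circ)} .
\]
\end{definition}

\begin{problem}[L\'angi and Wang \cite{LW}]\label{prob:main}
Determine $m^{HT}(n,d)=\inf\{\mu_n^{HT}(B):B\in\Kdo\}$.
\end{problem}

Our main result, Theorem~\ref{thm:main}, states that
\begin{equation}\label{eq:intro}
1-\frac{\lambda_d(Q_n(B))}{\lambda_d(B)}\leq Cd^{13}\,n^{-\frac2{d-1}}\,\delta(B)
\qquad\hbox{for all } B\in\Kdo,\ n\geq2^d,
\end{equation}
and that consequently
\[
m^{HT}(n,d)=\frac{4^d}{d!\,\kappa_d}\qquad\hbox{for all } n\geq (Cd)^{7d}.
\]
The cube shows that the last formula fails for $n<2^d$, so the logarithm of our threshold is optimal up to a factor of order $\log d$. We do not find the exact threshold. In particular, we do not settle the conjecture of \cite{LW} that it equals six in the plane. The proofs do not use the results of \cite{OAI}, although Section~\ref{sec:flow} is indebted to its method, as explained there.

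The paper is organized as follows. In Section~\ref{sec:flow} we prove an integral inequality that strengthens Mahler's. In Section~\ref{sec:pairs} we deduce that if $\delta(B)$ is small, then the triangle inequality in the dual norm is nearly tight for most pairs of a certain kind. In Section~\ref{sec:stab} we use this to approximate $B$ by a polytope with at most $2^d$ vertices. Section~\ref{sec:HT} contains the main theorem, and Section~\ref{sec:rem} contains remarks and open questions.

\section{An integral inequality for support functions}\label{sec:flow}

We call $B\in\Kdo$ \emph{smooth} if $h_B$ is $C^\infty$ away from $o$ and its Hessian has rank $d-1$ there. Smooth bodies are dense in $\Kdo$ (see \cite{Schneider}). In this section and the next, $B$ is smooth, $h=h_B$, and $K=B^\circ=\{h\leq1\}$. For $x\neq o$, set
\[
W_x(y)=\frac12\int_{-1}^1h(y+sx)\,ds .
\]
Since $\nabla^2h(\xi)=O(1/|\xi|)$, the Hessian of $W_x$ has at most a logarithmic singularity along the segment $[-x,x]$. Hence it is locally in $L^q$ for every $q<\infty$. The function $W_x$ is convex and $W_x-h$ is bounded, so the range of $\nabla W_x$ lies between $B$ and its interior. Therefore
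\begin{equation}\label{eq:mass}
\int_{\R^d}\det\nabla^2W_x(y)\,dy=\lambda_d(B).
\end{equation}

\begin{theorem}\label{thm:flow}
For every smooth $B\in\Kdo$,
\begin{equation}\label{eq:flow}
\int_{\R^d}\int_{\R^d}e^{-\frac12(h(y+x)+h(y-x))}\det\nabla^2W_x(y)\,dy\,dx\geq4^d .
\end{equation}
\end{theorem}

\begin{remark}\label{rem:Mahler}
We have $h(y+x)+h(y-x)\geq2h(x)$ and $\int e^{-h}=d!\lambda_d(K)$. By \eqref{eq:mass}, the left-hand side of \eqref{eq:flow} is thus at most $d!\lambda_d(K)\lambda_d(B)$. By continuity, we obtain Mahler's inequality $\delta(B)\geq0$ for all $B\in\Kdo$.
\end{remark}

The analogue of \eqref{eq:flow} in which $h$ is averaged only over the two endpoints of the segment, with the bound $\pi^d$, is essentially Berndtsson's form \cite{Berndtsson} of a theorem of Kuperberg \cite{Kuperberg}. Two ideas in our proof come from \cite{OAI}. One is to compare the volume product with a complex Monge-Amp\`ere mass that does not depend on the body. The other is the use of the triangle wave, which appears there as a boundary coordinate of a conformal map of Gross \cite{Gross}. We deform the triangle wave by the heat equation instead.

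We integrate by parts using the Piola identity: if $A$ is a smooth matrix field on $\R^d$ that is symmetric and has $\partial_kA_{ij}$ symmetric in $i,j,k$, then
\begin{equation}\label{eq:Piola}
\dv\big((\Cof A)X\big)=\tr\big((\Cof A)\nabla X\big)
\end{equation}
for every smooth vector field $X$. In this section $A$ is an average of $\nabla^2h$ over a curve in the span of $x$ and $y$, and it is singular when $x,y$ are linearly dependent. To control this, let
\[
\Lambda(x,y)=\int_0^{2\pi}\frac{d\theta}{|x\sin\theta+y\cos\theta|}.
\]
If $\alpha\geq\beta$ are the singular values of the matrix $(x,y)$, then $\Lambda\leq C\alpha^{-1}(1+\log(\alpha/\beta))$. Thus $(1+\Lambda)^de^{-r(|x|+|y|)}$ is integrable on $\R^{2d}$ for every $r>0$. All integrands in this section are dominated by multiples of such functions. The mollifications of $h$ satisfy $\nabla^2h(\xi)=O(1/|\xi|)$ uniformly, so each integration by parts in $x$ or $y$ is justified by mollifying $h$ and using dominated convergence.

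We need two lemmas. The first is a classical fact about complex norms, whose proof we include.

\begin{lemma}\label{lem:circle}
Let $\Psi(x,y)$ and $A(x,y)$ be the averages of $h(x\sin\theta+y\cos\theta)$ and of $\nabla^2h(x\sin\theta+y\cos\theta)$ over $\theta\in[0,2\pi]$. Then $\int_{\R^{2d}}e^{-\Psi}\det A=(2\pi)^d$.
\end{lemma}

\begin{proof}
In the variable $z=x+iy$, the function $\Psi$ is a norm on $\mathbb C^d$. As $\nabla_x\nabla_y\Psi$ is symmetric, $A=(4\Psi_{j\bar k})$, where the subscripts denote derivatives in $z_j$ and $\bar z_k$. Put $\psi=|z|-\Psi$ and $\Phi=\Psi+r\psi$ for $r\in[0,1]$. Homogeneity gives $2\sum_jz_j\psi_j=\psi$ and $2\sum_jz_j\Phi_{j\bar k}=\Phi_{\bar k}$. The cofactors $D_{jk}$ of $(\Phi_{j\bar k})$ satisfy $\sum_k\partial D_{jk}/\partial\bar z_k=0$. Hence
\[
\frac{d}{dr}\int e^{-\Phi}\det(\Phi_{j\bar k})
=\int e^{-\Phi}\Big(\sum_{j,k}D_{jk}\Phi_{\bar k}\psi_j-\psi\det(\Phi_{j\bar k})\Big)=0 .
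\]
For $\Phi=|z|$ we have $\det(4\Phi_{j\bar k})=2^{d-1}|z|^{-d}$, and $\int e^{-|z|}2^{d-1}|z|^{-d}=(2\pi)^d$.
\end{proof}

Let $c(t,s)$ be the solution of the heat equation $\dot c=c''$ with $c(t,s+2)=-c(t,s)$ and $c(0,s)=s$ for $|s|\leq1$. Dots and primes denote derivatives in $t$ and $s$, and $\av$ denotes the average over a period in $s$. Set $J=c'^2-cc''$ and $\gamma=c'(t,0)$.

\begin{lemma}\label{lem:wave}
For $t>0$ we have $|c|,|c'|\leq1$, $J\geq\gamma^2/2>0$, and
\[
\av\big(|cx+c'y|^{-1}\big)\leq C\gamma^{-3}\Lambda(x,y).
\]
\end{lemma}

\begin{proof}
On $[-1,1]$, the function $c'$ solves the heat equation with initial value $1$ and boundary values $0$. By the maximum principle $|c|,|c'|\leq1$, and on $(-1,1)$ the even function $c'$ is positive and nonincreasing in $t$. Hence it is concave in $s$. For $0<s\leq1$ this gives
\[
c'\geq(1-s)\gamma,\qquad c\geq\frac{s(\gamma+c')}2,\qquad -c''\geq\frac{\gamma-c'}{s}\geq0 .
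\]
Thus $J\geq\gamma^2/2$ and $c^2+c'^2\geq\gamma^2/5$, and by symmetry both hold for all $s$. During a period the point $(c',c)$ winds once around the origin, with angular speed $J/(c^2+c'^2)\geq\gamma^2/4$. Changing the variable from $s$ to the angle proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
For $t>0$ and linearly independent $x,y$, define
\[
\xi=cx+c'y,\qquad \zeta=\frac{\xi'}{J},\qquad k=\frac{c''^2-c'c'''}{J^2}.
\]
Using $J'=c'c''-cc'''$, one checks that
\begin{equation}\label{eq:frame}
\zeta'=-k\xi,\quad x=c'\zeta-\frac{c''}J\xi,\quad y=-c\zeta+\frac{c'}J\xi,\quad
\dot\xi=\xi''=J'\zeta-Jk\xi .
\end{equation}
The matrix expressing $(\xi,\zeta)$ in terms of $(x,y)$ has constant determinant $-1$. Hence the last formula implies that $\dot\zeta-Jk\zeta$ is a multiple of $\xi$.

Put $b=\nabla h(\xi)$, $M=\nabla^2h(\xi)$, $p=M\zeta$ and $\ell=\ip{M\zeta}{\zeta}\geq0$. Since $M\xi=0$,
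\[
b'=Jp,\qquad Mx=c'p,\qquad \ip px=c'\ell,\qquad \ip py=-c\ell .
\]
We define
\[
A=\av(M),\qquad H=\av\big(k\,h(\xi)\big),\qquad I(t)=\int_{\R^{2d}}e^{-H}\det A .
\]
The matrix $A$ is positive definite. Integration by parts in $s$ gives
\[
H=-\av\ip b{\zeta'}=\av\ip{b'}\zeta=\av(J\ell).
\]

First we bound $H$ from below. As $|c|,|c'|\leq1$, we have
$2J\ell\geq|\ip{b'}{y+x}|+|\ip{b'}{y-x}|$. For $w$ in the span of $x$ and $y$, the $4$-periodic function $\ip bw$ takes both values $\pm h(w)$, and so $\av|\ip{b'}w|\geq h(w)$. Therefore
\begin{equation}\label{eq:Hlower}
H\geq\tfrac12\big(h(y+x)+h(y-x)\big).
\end{equation}

Next we show that $I$ is nonincreasing. Set $X=\av(c''p)$ and $Y=\av(c'''p)$. The identity $\zeta'=-k\xi$ means that $(c'/J)'=-kc$ and $(c''/J)'=-kc'$. Thus
\begin{equation}\label{eq:gradH}
\nabla_xH=\av(kcb)=\av(c'p)=Ax,\qquad \nabla_yH=\av(kc'b)=X .
\end{equation}
Let $T$ be the derivative of $\nabla^2h$ at $\xi$ in the direction $\zeta$. By homogeneity, the derivative in the direction $\xi$ is $-M$. Hence
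\[
\dot M=J'T+JkM,\qquad \nabla_xp=cT+\frac{c'}JM,\qquad \nabla_yp=c'T+\frac{c''}JM .
\]
It follows that $\dot M=c''\nabla_yp-c'''\nabla_xp$, and so
\begin{equation}\label{eq:Adot}
\dot A=\nabla_yX-\nabla_xY .
\end{equation}
Furthermore, $\dot H=\av\big(\ip{b'}{\dot\zeta}-\ip{\dot b}{\zeta'}\big)$, where $\ip{\dot b}{\zeta'}=-k\ip{M\dot\xi}{\xi}=0$. Thus $\dot H=\av(J^2k\ell)$. Since $\ip xY=\av(c'c'''\ell)$, we get
\begin{equation}\label{eq:Hdot}
\dot H+\ip xY=\av(c''^2\ell).
\end{equation}

After an integration by parts in $s$, both $X$ and $Y$ are averages of $b$ with smooth weights. So they are bounded and their gradients are $O(\Lambda)$, locally uniformly in $t$. The field $A$ satisfies the hypothesis of \eqref{eq:Piola} both in $x$ and in $y$. By \eqref{eq:gradH}--\eqref{eq:Hdot},
\begin{align*}
\dot I&=\int e^{-H}\Big(\tr\big((\Cof A)(\nabla_yX-\nabla_xY)\big)-\dot H\det A\Big)\\
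&=\int e^{-H}\Big(\ip{A^{-1}X}{X}-\ip xY-\dot H\Big)\det A\\
&=\int e^{-H}\Big(\ip{A^{-1}X}{X}-\av(c''^2\ell)\Big)\det A .
\end{align*}
With $w=A^{-1}X$, the last bracket equals $-\av\ip{M(c''\zeta-w)}{c''\zeta-w}\leq0$. Hence $\dot I\leq0$.

Finally we pass to the limits. Multiplying $c$ by $r>0$ divides $A$ and $H$ by $r$, which by homogeneity does not change the integral. As $t\to\infty$, the function $\frac{\pi^2}8e^{\pi^2t/4}c$ tends to $\sin(\pi s/2)$ with all its derivatives. For this limit $k=1$, and $H$ and $A$ are the functions of Lemma~\ref{lem:circle} evaluated at $(x,\pi y/2)$. By dominated convergence $I(t)\to(2/\pi)^d(2\pi)^d=4^d$, and so $I(t)\geq4^d$ for all $t>0$.

As $t\to0$, we have $c\to s$ and $c'\to1$ on $(-1,1)$, and therefore $A\to\nabla^2W_x(y)$. Now \eqref{eq:flow} follows from \eqref{eq:Hlower}, Lemma~\ref{lem:wave} and dominated convergence.
\end{proof}

\section{Near equality in the triangle inequality}\label{sec:pairs}

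We use two probability measures on $\bd K$. The first is the cone measure $\nu$, which is the distribution of $x/h(x)$ for $x$ uniform in $K$. The second, $\sigma$, is defined by
\[
\int f\,d\sigma=\frac1{d\lambda_d(B)}\int_{\Sph^{d-1}}f\,dS_B
\]
for continuous, positively $1$-homogeneous $f$, where $S_B$ is the surface area measure of $B$. For $x,u\in\bd K$, let
\[
g(x,u)=2-\max\{h(x+u),h(x-u)\}=\min_{b\in B}\big(2-|\ip bx|-|\ip bu|\big)\geq0 .
\]

\begin{theorem}\label{thm:pairs}
There is an absolute constant $C_1$ such that every smooth $B\in\Kdo$ satisfies
\[
\iint g(x,u)\,d\nu(x)\,d\sigma(u)\leq C_1d\,\delta(B).
\]
\end{theorem}

The proof uses three lemmas. Fix $x\in\bd K$, let $v=\nabla h(x)$, and define the nonnegative convex functions
\[
U_s(y)=h(y+sx)-\ip v{y+sx},\qquad V_s(y)=U_s(-y).
\]
As functions of $s$ they are convex, nonincreasing and $2$-Lipschitz, because
$\partial_sU_s=\ip{\nabla h(y+sx)}x-1\in[-2,0]$. Note that $U_s+V_s=h(y+sx)+h(y-sx)-2s$. Let
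\[
\varepsilon(x)=\frac1{\lambda_d(B)}\int\min\{U_1+V_1,1\}\det\nabla^2W_x\,dy .
\]

\begin{lemma}\label{lem:eps}
We have $\int\varepsilon\,d\nu\leq2\delta(B)$.
\end{lemma}

\begin{proof}
In \eqref{eq:flow}, replace $(x,y)$ by $(rx,ry)$ with $x\in\bd K$, and integrate in $r>0$. This yields
\[
4^d\leq d!\,\lambda_d(K)\iint\Big(1+\frac{U_1+V_1}2\Big)^{-d}\det\nabla^2W_x\,dy\,d\nu(x).
\]
Now apply \eqref{eq:mass} and the inequality $(1+t/2)^{-d}\leq1-\frac12\min\{t,1\}$ for $t\geq0$.
\end{proof}

It remains to bound $\int g(x,u)\,d\sigma(u)$ in terms of $\varepsilon=\varepsilon(x)$. For a function $f$ of $y$, we set
\[
D=\frac{\Cof\nabla^2W_x}{d\lambda_d(B)},\qquad Lf=\tr(D\nabla^2f),\qquad \Gamma(f)=\ip{D\nabla f}{\nabla f}.
\]
The matrix field $D$ is even, positive semidefinite, and smooth outside $[-x,x]$. It is locally in every $L^q$ with $q<\infty$, and is $O(|y|^{1-d})$ at infinity. By \eqref{eq:Piola} and mollification, it is divergence-free as a distribution. We have $Lf\geq0$ for convex $f$, and $L(\phi(f))=\phi'(f)Lf+\phi''(f)\Gamma(f)$.

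\begin{lemma}\label{lem:a}
There is some $a\in[1+\frac1d,1+\frac2d]$ such that $U=U_a$, $V=V_a$ and $G=U+V$ satisfy
\[
\int\min\{V,1\}\,LU\leq8\varepsilon,\qquad
\int\min\{U_1,1\}\,LV\leq8\varepsilon,\qquad
\int_{\{G\geq2\}}LG\leq16\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $\rho=1+\frac1d$, so that $\rho^{d+1}\leq4$. Consider
\[
\widetilde W(y)=\frac12\int_{-1}^{1+2/d}h(y+sx)\,ds,\qquad \widetilde G=U_{1+2/d}+V_1 .
\]
With $\tilde y=(y+x/d)/\rho$, we have $\nabla^2\widetilde W(y)=\nabla^2W_x(\tilde y)$ and $\widetilde G(y)=\rho(U_1+V_1)(\tilde y)$. Hence
\[
\int\min\{\widetilde G,1\}\det\nabla^2\widetilde W\leq4\varepsilon\lambda_d(B).
\]
Positive semidefinite matrices satisfy $\det(A_1+A_2)\geq\tr((\Cof A_1)A_2)$, and so
\[
\det\nabla^2\widetilde W\geq\frac{d\lambda_d(B)}2\int_{1+1/d}^{1+2/d}LU_s\,ds .
\]
Thus $\int\min\{\widetilde G,1\}\,LU_a\leq8\varepsilon$ for some $a$ in the stated interval. All three estimates follow from this, using $\widetilde G\geq V_1\geq V$, $\widetilde G\geq G-1$ and the symmetry $y\mapsto-y$.
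\end{proof}

We fix this value of $a$ and let $q=(U_1-U)/(a-1)$. By the properties of $s\mapsto U_s$, for $y\neq-ax$ we have
\begin{equation}\label{eq:q}
0\leq1-\ip{\nabla h(y+ax)}x\leq q(y)\leq d\min\{U_1(y),1\}.
\end{equation}
Moreover, $Lq\geq-d\,LU$ almost everywhere.

\begin{lemma}\label{lem:Green}
We have $\displaystyle\int_{\{G\leq3\}}\min\{q(y),q(-y)\}\,\Gamma(G)\,dy\leq Cd\varepsilon$.
\end{lemma}

\begin{proof}
Fix a smooth, concave, nondecreasing function $\phi$ on $[0,\infty)$ with $\phi(0)=0$, with $\phi''=-1$ on $[0,3]$, and constant on $[4,\infty)$. The vector field
\[
Z=q\,\phi'(V)\nabla V-\phi(V)\nabla q
\]
lies in $W^{1,3/2}_{\rm loc}$. Hence
\[
\dv(DZ)=q\,\phi''(V)\Gamma(V)+q\,\phi'(V)LV-\phi(V)Lq .
\]
The field $Z$ is bounded, and $\nabla q=O(1/|y|)$ at infinity. Since $K$ is strictly convex, $V$ tends to infinity along every ray from $o$ except the one through $-x$. So $Z\to0$ along almost every ray, and the flux of $DZ$ through the sphere of radius $R$ tends to zero as $R\to\infty$. By \eqref{eq:q} and Lemma~\ref{lem:a},
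\[
\int_{\{V\leq3\}}q\,\Gamma(V)\leq Cd\int\min\{U_1,1\}\,LV+Cd\int\min\{V,1\}\,LU\leq Cd\varepsilon .
\]
By symmetry, the same bound holds for $\int_{\{U\leq3\}}q(-y)\Gamma(U)$. The lemma follows, because $U,V\leq G$ and $\Gamma(G)\leq2\Gamma(U)+2\Gamma(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
We transfer the estimate of Lemma~\ref{lem:Green} to infinity, where $D$ determines the surface area measure of $B$. Define
\[
F_+(y)=\min_{b\in B}\Big(h(y+ax)-\ip b{y+ax}+G(y)\big(1-\ip bx\big)\Big)
\]
and $F(y)=\min\{F_+(y),F_+(-y)\}$. Choosing $b=\nabla h(y+ax)$ and using \eqref{eq:q}, we obtain
\begin{equation}\label{eq:F}
0\leq F(y)\leq G(y)\min\{q(y),q(-y)\}.
\end{equation}
Since $1+\ip bx\geq0$ for $b\in B$, the function
\[
3G-F_+=\max_{b\in B}\Big(V+\ip{b-v}{y+ax}+\big(1+\ip bx\big)G\Big)
\]
is convex. As $G$ is even, $3G-F$ is convex as well.

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. The singularities of $G$ and $D$ lie on $[-ax,ax]$, where $G=0$. Thus, for $R\geq1$, the function $\psi=\chi(G/R)-\chi(G)$ is smooth, takes values in $[0,1]$, and has compact support in $\{G\geq2\}$. Convexity gives $\int(3G-F)L\psi\geq0$, and hence
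\[
\int F\,L\psi\leq3\int\psi\,LG\leq48\varepsilon .
\]
Also $L(\chi(G))\leq\chi''(G)\Gamma(G)$, so \eqref{eq:F} and Lemma~\ref{lem:Green} give $\int F\,L(\chi(G))\leq Cd\varepsilon$. Adding the two estimates,
\begin{equation}\label{eq:R}
\int F\,L\big(\chi(G/R)\big)\leq Cd\varepsilon\qquad\hbox{for all }R\geq1 .
\end{equation}

Replace $y$ by $Ry$ and let $R\to\infty$. Locally uniformly away from $o$, the function $G(Ry)/R$ tends to $2h(y)$ with all its derivatives, the matrix $R^{d-1}\Cof\nabla^2W_x(Ry)$ tends to $\Cof\nabla^2h(y)$, and $F(Ry)/R$ tends to
\[
F_\infty(y)=\min_{b\in B}\Big(h(y)-|\ip by|+2h(y)\big(1-\ip bx\big)\Big).
\]
For a unit vector $u$ we have $\Cof\nabla^2h(ru)=r^{1-d}f_B(u)\,u\otimes u$, where $f_B$ is the density of $S_B$ (see \cite[Section 2.5]{Schneider}). So the left-hand side of \eqref{eq:R} tends to
\[
\frac1{d\lambda_d(B)}\int_{\Sph^{d-1}}F_\infty(u)\int_0^\infty r\,\frac{\partial^2}{\partial r^2}\chi\big(2rh(u)\big)\,dr\,dS_B(u)=\int F_\infty\,d\sigma .
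\]
On $\bd K$ we have $F_\infty(u)\geq g(x,u)$. Therefore $\int g(x,u)\,d\sigma(u)\leq Cd\,\varepsilon(x)$, and Lemma~\ref{lem:eps} completes the proof.
\end{proof}

\section{Inscribed polytopes with at most \texorpdfstring{$2^d$}{2\textasciicircum d} vertices}\label{sec:stab}

Given $B\in\Kdo$ and a basis $e_1,\ldots,e_d$ of $\R^d$, we write $w_\tau=\sum_k\tau_ke_k$ for $\tau\in\{-1,1\}^d$, and set
\begin{equation}\label{eq:P}
P=\conv\big\{w_\tau/\|w_\tau\|_B:\tau\in\{-1,1\}^d\big\}\subseteq B .
\end{equation}
Thus $P$ is obtained by projecting the vertices of a parallelotope radially onto $\bd B$. The result of this section is a linear stability estimate for Mahler's inequality.

\begin{theorem}\label{thm:stab}
For every $B\in\Kdo$ there is a basis for which
\[
\lambda_d(B\setminus P)\leq Cd^{10}\,\delta(B)\,\lambda_d(B).
\]
\end{theorem}

In the next two lemmas $B$ is smooth, $\delta=\delta(B)$, and $h,K,\nu,\sigma,g$ are as before.

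\begin{lemma}\label{lem:basis}
There are $u_1,\ldots,u_d\in\bd K$ such that $\int g(x,u_k)\,d\nu(x)\leq2C_1d^2\delta$ for every $k$, and
\begin{equation}\label{eq:basis}
\max_k|\ip w{u_k}|\leq\|w\|_B\leq2d\sum_k|\ip w{u_k}|\qquad\hbox{for all }w\in\R^d .
\end{equation}
\end{lemma}

\begin{proof}
Let $N$ be the compact set of those $u\in\bd K$ with $\int g(x,u)\,d\nu(x)\leq2C_1d^2\delta$. By Theorem~\ref{thm:pairs}, $\sigma(N)\geq1-\frac1{2d}$. The chords of $B$ parallel to $w\neq o$ have length at most $2|w|/\|w\|_B$. Hence Cauchy's formula for the projection $B|w^\perp$ gives
\[
\frac{\|w\|_B}d\leq\frac{2|w|\,\lambda_{d-1}(B|w^\perp)}{d\lambda_d(B)}
=\int|\ip wu|\,d\sigma(u)\leq\max_{u\in N}|\ip wu|+\frac{\|w\|_B}{2d}.
\]
So $\|w\|_B\leq2d\max_{u\in N}|\ip wu|$, and in particular $N$ spans $\R^d$. Choose $u_1,\ldots,u_d\in N$ with the largest absolute determinant. By Cramer's rule, every element of $N$ is a combination of them with coefficients in $[-1,1]$. This proves the upper bound in \eqref{eq:basis}. The lower bound holds since $u_k\in B^\circ$.
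\end{proof}

\begin{lemma}\label{lem:outer}
If $e_1,\ldots,e_d$ is the basis dual to $u_1,\ldots,u_d$, then $\int(1-h_P)\,d\nu\leq Cd^6\delta$.
\end{lemma}

\begin{proof}
Let $t=d^{-2}$. Define $T_kx=x+tu_k$ if $h(x+tu_k)\geq h(x-tu_k)$, and $T_kx=x-tu_k$ otherwise. Along each line parallel to $u_k$, the difference $h(x+tu_k)-h(x-tu_k)$ is nondecreasing. So $T_k$ moves two complementary half-lines apart, and it is injective and preserves volume. Moreover,
\begin{align*}
0\leq h(x)+t-h(T_kx)&=\min_{b\in B}\Big(h(x)-|\ip bx|+t\big(1-|\ip b{u_k}|\big)\Big)\\
&\leq\max\{h(x),t\}\;g\big(x/h(x),u_k\big).
\end{align*}
For $x\in K$, put $x_0=x$ and $x_k=T_kx_{k-1}$. All these points lie in $(1+\frac1d)K$. Let
\[
E(x)=h(x)+dt-h(x_d)=\sum_{k=1}^d\big(h(x_{k-1})+t-h(x_k)\big).
\]
Changing variables in each term, we obtain
\begin{equation}\label{eq:E}
\int_KE\leq\Big(1+\frac1d\Big)^{d+1}\lambda_d(K)\sum_k\int g(x,u_k)\,d\nu(x)\leq Cd^3\delta\,\lambda_d(K).
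\end{equation}

Write $x_d=x+t\sum_k\tau_ku_k$ with $\tau\in\{-1,1\}^d$, and take $b\in B$ with $\ip b{x_d}=h(x_d)$. Then
\[
E(x)=\big(h(x)-\ip bx\big)+t\sum_k\big(1-\tau_k\ip b{u_k}\big),
\]
and every term is nonnegative. As $\ip{w_\tau}{u_k}=\tau_k$, inequality \eqref{eq:basis} gives $\|w_\tau-b\|_B\leq2d^3E(x)$, and hence $1\leq\|w_\tau\|_B\leq1+2d^3E(x)$. So the point $w_\tau/\|w_\tau\|_B$ of $P$ is within $4d^3E(x)$ of $b$ in the norm $\|\cdot\|_B$. It follows that $h(x)-h_P(x)\leq5d^3E(x)$. The lemma now follows from \eqref{eq:E}, since
$\int_K(h-h_P)=\frac d{d+1}\lambda_d(K)\int(1-h_P)\,d\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
First let $B$ be smooth, and take the basis of Lemma~\ref{lem:outer}. By \eqref{eq:basis},
\begin{equation}\label{eq:sandwich}
B\subseteq\conv\{w_\tau:\tau\in\{-1,1\}^d\}\subseteq2d^2P\subseteq2d^2B .
\end{equation}
Let $P'=\conv\big(P\cup\frac d{d+1}B\big)$. On $\bd K$ we have $\frac d{d+1}\leq h_{P'}\leq1$, and so $h_{P'}^{-d}\leq1+4d(1-h_P)$. Hence
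\[
\lambda_d(P'^\circ)=\lambda_d(K)\int h_{P'}^{-d}\,d\nu\leq(1+Cd^7\delta)\lambda_d(K).
\]
Applying Remark~\ref{rem:Mahler} to $P'$, we get
\[
\lambda_d(P')\geq\frac{4^d}{d!\,\lambda_d(P'^\circ)}\geq\frac{1-\delta}{1+Cd^7\delta}\,\lambda_d(B).
\]
Thus $\lambda_d(B\setminus P')\leq Cd^7\delta\,\lambda_d(B)$.

Now we compare $P$ with $P'$ along rays. Let $b\in\bd B$ and $(1-r)b\in\bd P'$, with $0\leq r<1$. Write
\[
(1-r)b=(1-\theta)p+\theta\tfrac d{d+1}b',\qquad p\in P,\ b'\in B,\ \theta\in[0,1].
\]
Taking $\|\cdot\|_B$ shows that $\theta\leq(d+1)r$. By \eqref{eq:sandwich}, $\|(1-r)b\|_P\leq1+2d^2\theta\leq1+3d^3r$, and therefore $1/\|b\|_P\geq1-4d^3r$. The function $r\mapsto1-\max\{1-r,0\}^d$ is concave and vanishes at $0$, so
\[
1-\|b\|_P^{-d}\leq4d^3\big(1-\|b\|_{P'}^{-d}\big).
\]
Integrating with respect to the cone measure of $B$ gives $\lambda_d(B\setminus P)\leq4d^3\lambda_d(B\setminus P')$, which proves the theorem for smooth bodies.

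A general $B\in\Kdo$ is a limit of smooth bodies. By \eqref{eq:sandwich}, a subsequence of the corresponding bases converges to a basis, and the estimate passes to the limit.
\end{proof}

\section{Minimal Holmes-Thompson volumes of inscribed polytopes}\label{sec:HT}

We can now prove our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following hold for every $d\geq2$ and $B\in\Kdo$.
\begin{enumerate}
\item[(1)] If $n\geq2^d$, then
\[
1-\frac{\lambda_d(Q_n(B))}{\lambda_d(B)}\leq Cd^{13}\,n^{-\frac2{d-1}}\,\delta(B).
\]
\item[(2)] If $n\geq(Cd)^{7d}$, then
\[
m^{HT}(n,d)=\frac{4^d}{d!\,\kappa_d},
\]
and $\mu_n^{HT}(B)=m^{HT}(n,d)$ if and only if $\delta(B)=0$.
\item[(3)] If $n\geq(Cd)^{7d}$, then
\[
\lambda_d(Q_n(B))\,\lambda_d(Q_n(B^\circ))\geq\frac{4^d}{d!}.
\]
\end{enumerate}
\end{theorem}

By \cite[Theorem 1.1]{OAI}, $\delta(B)=0$ holds exactly for the linear images of Hanner polytopes, so these are the minimizers in (2).

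The proof needs two known facts. The first is the usual quantitative form of Macbeath's theorem. The second is the volume argument used to bound the number of facets of a $0/1$-polytope (see \cite{Ziegler}).

\begin{lemma}\label{lem:Macbeath}
For $k\geq d+1$, every convex body $R\subset\R^d$ contains a polytope with at most $k$ vertices and volume at least $(1-Cd\,k^{-2/(d-1)})\lambda_d(R)$.
\end{lemma}

\begin{proof}
By \cite{Macbeath}, the relative volume of the largest such polytope is minimal when $R$ is the Euclidean unit ball. The sphere $\Sph^{d-1}$ has a $\theta$-net of at most $k$ points with $\theta=Ck^{-1/(d-1)}$. If $\theta\geq1$, the claim is trivial. Otherwise the convex hull of the net contains the ball of radius $1-\theta^2/2$ about $o$.
\end{proof}

\begin{lemma}\label{lem:count}
The boundary of the polytope $P$ in \eqref{eq:P} has a triangulation with at most $2d!$ simplices of dimension $d-1$.
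\end{lemma}

\begin{proof}
We may assume that $e_1,\ldots,e_d$ is the standard basis. Triangulate $\bd P$ without new vertices. The cones over the $(d-1)$-simplices do not overlap, and each is spanned by $d$ linearly independent vectors $w_\tau$. The determinant of these vectors is a nonzero multiple of $2^{d-1}$. So each cone meets $[-1,1]^d$ in a set of volume at least $2^{d-1}/d!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First we prove (1). Let $P$ be given by Theorem~\ref{thm:stab}. Note that $2^d\leq2d!$ and $d!\leq d^{d-1}$. If $2^d\leq n<2(d+2)\,d!$, then $n^{2/(d-1)}\leq Cd^2$, and $P$ itself gives the estimate.

For larger $n$, let $k=\lfloor(n-2^d)/(2d!)\rfloor$. Then $k\geq d+1$ and $k\geq n/(4d!)$. Within each cone of Lemma~\ref{lem:count}, the polytope $P$ is cut out by a single half-space. Hence these cones divide $B\setminus P$, up to a null set, into at most $2d!$ non-overlapping convex bodies. Apply Lemma~\ref{lem:Macbeath} to each of them, and let $Q$ be the convex hull of $P$ and the resulting polytopes. Then $Q\subseteq B$ has at most $n$ vertices, and
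\[
\lambda_d(B\setminus Q)\leq Cd\,k^{-\frac2{d-1}}\lambda_d(B\setminus P)
\leq Cd^{13}n^{-\frac2{d-1}}\delta(B)\lambda_d(B).
\]

Now we prove (2) and (3). If $n\geq(Cd)^{7d}$ with $C$ large enough, then the estimate just obtained gives $\lambda_d(Q_n(B))\geq(1-\delta/2)\lambda_d(B)$, where $\delta=\delta(B)\in[0,1)$. Thus
\[
\frac{1-\delta/2}{1-\delta}\cdot\frac{4^d}{d!\,\kappa_d}\leq\mu_n^{HT}(B)\leq\frac1{1-\delta}\cdot\frac{4^d}{d!\,\kappa_d}.
\]
The cube has $\delta=0$, and (2) follows. Finally, (3) follows from $\delta(B^\circ)=\delta$ and $(1-\delta/2)^2\geq1-\delta$.
\end{proof}

\section{Additional remarks and open questions}\label{sec:rem}

\begin{remark}
Three features of \eqref{eq:intro} are best possible. The cube shows that the range $n\geq2^d$ cannot be enlarged. The exponent of $n$ is the correct one for the Euclidean ball. Finally, $\delta(B)$ cannot be replaced by a higher power. Indeed, for fixed $d$ and $n$ the bodies
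\[
B_\eta=\{x\in[-1,1]^d:|x_d|\leq1-\eta x_1^2\}
\]
have $\delta(B_\eta)=O(\eta)$ as $\eta\to0$. Projecting onto the $(x_1,x_d)$-plane shows that $Q_n(B_\eta)$ misses a volume of order at least $\eta$. We made no attempt to optimize the power $d^{13}$.
\end{remark}

Let $N(d)$ be the least $n$ with $m^{HT}(n,d)=4^d/(d!\,\kappa_d)$. We have shown that
\[
2^d\leq N(d)\leq(Cd)^{7d}.
\]
The results of \cite{LW} give $N(2)>4$, and its Conjecture 1 asserts that $N(2)\leq6$.

\begin{remark}
The planar equipartition argument of \cite{IS} gives $N(2)\leq8$. After a linear transformation, the standard basis vectors lie on the boundary of $K=B^\circ$, and the axes cut $K$ into four parts of equal area. Then $|x_1|+|x_2|\leq\lambda_2(K)/2$ on $K$, so $B$ contains the square $S=[-r,r]^2$ with $r=2/\lambda_2(K)$. Add to $S$ four points at which the lines $x_i=\pm1$ support $B$. Their convex hull $Q$ has at most eight vertices, and its area is at least the mixed area $V(Q,S)=4r=8/\lambda_2(K)$.
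\end{remark}

The proofs of Mahler's inequality for unconditional bodies in \cite{Meyer}, and near Hanner polytopes in \cite{NPRZ,Kim}, are built on $3^d-1$ test points. This suggests the following question.

\begin{problem}
Is $N(d)\leq C^d$? Is even $N(d)\leq3^d-1$?
\end{problem}

Theorem~\ref{thm:stab} does not assert that $P$ is close to a Hanner polytope.

\begin{problem}
Is there, for every $B\in\Kdo$, a linear image $H$ of a Hanner polytope with $\lambda_d(B\triangle H)\leq d^{C}\delta(B)\lambda_d(B)$?
\end{problem}

\end{document}
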